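\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fW}{\mathfrak{W}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gen}{gen}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Highest derivatives in families]{Highest derivatives and the local Langlands correspondence in families}
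\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field. If the highest Bernstein--Zelevinsky derivative of a smooth representation of $GL_n(F)$ has order $m$, it is a representation of $GL_{n-m}(F)$ and also a sheaf on the moduli space of $m$-dimensional Langlands parameters. We prove that this sheaf determines the representation, up to pieces whose highest derivative has smaller order, and we determine exactly which sheaves occur. The result is an equivalence of categories, valid with $\ell$-adic integral and torsion coefficients for every $\ell\neq p$. The case $m=n$ is the local Langlands correspondence in families. We deduce a converse theorem for nilpotent gamma factors that assumes neither genericity nor irreducibility, and an unconditional characterization of the mod-$\ell$ correspondence of Vign\'eras, including its monodromy operator.
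\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
Throughout, $F$ is a $p$-adic field with uniformizer $\varpi$ and residue cardinality $q$. We put $G_n=GL_n(F)$ and $\nu=|\det|$. We fix a prime $\ell\neq p$, put $k=\overline{\mathbb F}_\ell$, and let $\Lambda$ be the ring of integers of $\Frac(W(k))(\sqrt q)$. A \emph{representation} is a smooth representation on a $\Lambda$-module, with no finiteness condition. This includes representations over any $\Lambda$-algebra, such as $k$, an Artin $k$-algebra, or $\CC$. A nontrivial character $\psi:F\to\Lambda^\times$ defines a character $\psi(u)=\psi(\sum u_{i,i+1})$ of the upper unitriangular group $U_n$. We write $i_{a,b}$ and $r_{a,b}$ for normalized parabolic induction and restriction along the standard parabolic subgroup with Levi factor $G_a\times G_b$.

Let $\cZ_n$ be the center of the category $\Rep(G_n)$, and let $\fX_n=\coprod_e\Spec e\cZ_n$, where $e$ runs over the primitive idempotents. By a theorem of Helm and Moss, $\fX_n$ is the coarse moduli scheme of $n$-dimensional representations of the Weil group $W_F$. We call its points \emph{parameters}. Parameters can be added, and twisted by $\nu$. A \emph{sheaf} is always quasi-coherent. A sheaf on $\fX_n$ is thus a $\cZ_n$-module $M$ with $M=\bigoplus_e eM$. It is \emph{supported} on a closed subscheme if the ideal of that subscheme kills it.

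Let $\Rep(G_a;\fX_m)$ be the category of sheaves on $\fX_m$ with a smooth action of $G_a$. For $V\in\Rep(G_{a+m})$, the $m$-th derivative is
\[
V^{(m)}=(r_{a,m}V)_{U_m,\psi}.
\]
The center $\cZ_m$ of the second factor acts on it, so it is an object of $\Rep(G_a;\fX_m)$. The \emph{level} of $V$ is the largest $m$ such that $V^{(m)}\neq0$, and that derivative is the \emph{highest derivative}. The zero representation has level $0$. We call $V\in\Rep(G_n)$ \emph{nongeneric} if $V^{(n)}=0$.

\subsection{On the converse theorem beyond generic representations}
The local Langlands correspondence in families \cite{EH,Hel16b,HM18} can be stated as follows: the functor $V\mapsto V^{(n)}$ identifies $\Rep(G_n)$, modulo nongeneric representations, with the category of sheaves on the space of $n$-dimensional parameters. This contains an existence statement and a uniqueness statement. Every family of parameters comes from a family of generic representations, and it determines the Whittaker model of that family. Moss \cite{Moss} proved that over Artin $k$-algebras the family is in turn determined by Rankin--Selberg gamma factors, provided the twists are allowed to have nilpotent coefficients.

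These results describe the top layer of the filtration of $\Rep(G_n)$ by level. In this paper we describe every layer.

For $j\le m$, the morphism $\fX_{m-j}\times\fX_j\to\fX_m\times\fX_j$ given by $(z,y)\mapsto(z\oplus y,y)$ is a closed immersion (Lemma~\ref{cancel}). We denote its image by $\{y\le x\}$, where $(x,y)$ are the coordinates on the target. For $j>m$ we let $\{y\le x\}$ be empty. The subscheme $\{\nu y\le x\}$ is its inverse image under $(x,y)\mapsto(x,\nu y)$.

\begin{defn}\label{cyc}
An object $Q$ of $\Rep(G_a;\fX_m)$ is \emph{cyclotomic} if, for $1\le j\le a$, the sheaf $Q^{(j)}$ on $\fX_m\times\fX_j$ is supported on $\{\nu y\le x\}$.

A representation of $G_n$ is \emph{pure of level $m$} if its level is at most $m$ and it has no nonzero subrepresentation or quotient of level less than $m$.
\end{defn}

Every representation of level at most $m$ has a canonical pure subquotient with the same $m$-th derivative. Irreducible representations are pure, and so are their deformations over Artin rings. Our main result is the following.

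\begin{thm}\label{main}
Let $1\le m\le n$. The functor $V\mapsto V^{(m)}$ is an equivalence from the category of representations of $G_n$ that are pure of level $m$ to the category of cyclotomic objects of $\Rep(G_{n-m};\fX_m)$. It induces an equivalence of abelian categories
\[
\frac{\{V\in\Rep(G_n)\text{ of level}\le m\}}{\{V\in\Rep(G_n)\text{ of level}<m\}}
\ \overset{\sim}{\longrightarrow}\
\{\text{cyclotomic objects of }\Rep(G_{n-m};\fX_m)\}.
\]
\end{thm}

For example, let $R$ be any $\Lambda$-algebra, let $x\in\fX_m(R)$, and let $Q$ be any smooth $R[G_{n-m}]$-module. The theorem gives a necessary and sufficient condition for $(Q,x)$ to be the highest derivative of an $R[G_n]$-module: the parameter of each derivative of $Q$, twisted by $\nu$, must be a summand of $x$. When this holds there is a unique pure such module. The condition is empty for $m=n$, where we recover the correspondence in families. That case is an input to our proof. For general $m$ the theorem appears to be new even over $\CC$.

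The uniqueness half can be expressed with gamma factors. Let $R$ be an Artin local $k$-algebra with residue field $k$. As in \cite[Cor.~3.7]{Moss}, the set $\cA_R^{\gen}(n)$ of \emph{nilpotent lifts} over $R$ consists of the Whittaker models of co-Whittaker $R[G_n]$-modules. The action of $\cZ_n$ gives a bijection $\fX_n(R)\to\cA_R^{\gen}(n)$, which we write $x\mapsto\pi(x)$. We say that an $R[G_n]$-module $V$ has \emph{infinitesimal character} $x\in\fX_n(R)$ if $\cZ_n$ acts on it through $x$. We then put $\gamma(V\times\widetilde\tau,X,\psi)=\gamma(\pi(x)\times\widetilde\tau,X,\psi)$.

\begin{thm}\label{converse}
Let $n\ge2$ and let $R$ be as above. Let $V_1,V_2$ be $R[G_n]$-modules with infinitesimal characters, both pure of level $m$. Suppose that $V_1^{(m)}\cong V_2^{(m)}$ as $R[G_{n-m}]$-modules, and that
\[
\gamma(V_1\times\widetilde\tau,X,\psi)=\gamma(V_2\times\widetilde\tau,X,\psi)
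\]
for every nilpotent lift $\widetilde\tau$ on $G_t$ with $1\le t\le\lfloor n/2\rfloor$. Then $V_1\cong V_2$.
\end{thm}

Moss's theorem is the case $m=n$, $V_i^{(n)}\cong R$.

\subsection{Characterizing the full mod-$\ell$ correspondence}
Moss characterized the semisimple mod-$\ell$ correspondence under the hypothesis that it extends to surjections from deformations of semisimple Weil group representations onto nilpotent lifts \cite[Thm.~1.4]{Moss}. We show in Section~\ref{sec:examples} that this hypothesis cannot hold. If deformations of representations are replaced by deformations of parameters, no hypothesis is needed, and highest derivatives bring in the monodromy operator.

Let $\cD(n)$ be the set of classes of $n$-dimensional Weil--Deligne representations $\phi=(\rho,N)$ over $k$ with $\rho$ semisimple and $N$ nilpotent. Each $\phi$ is a sum of indecomposable chains $\sigma\oplus\nu\sigma\oplus\dots\oplus\nu^{i-1}\sigma$ with $\sigma$ irreducible. Let $\phi^-$ be obtained by deleting the last term of each chain. Deligne--Langlands gamma factors of parameters are recalled in \S\ref{sec:gamma}.

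\begin{thm}\label{char}
There is exactly one collection of maps
\[
L_n:\cD(n)\to\operatorname{Irr}_k(G_n),\qquad L_{R,n}:\fX_n(R)\to\cA_R^{\gen}(n),
\]
indexed by $n$ and by the Artin local $k$-algebras $R$ with residue field $k$, such that:
\begin{enumerate}
\item $L_{R,1}$ is given by local class field theory;
\item $\gamma(L_{R,n}(x)\times L_{R',t}(y),X,\psi)=\gamma(x\otimes y,X,\psi)$ whenever $t<n$;
\item for $\phi=(\rho,N)$, the representation $L_n(\phi)$ has the same supercuspidal support as $L_{k,n}(\rho)$, and its highest derivative is $L_{\dim\phi^-}(\phi^-)$.
\end{enumerate}
All these maps are bijective, and $(L_n)$ is the correspondence of Vign\'eras \cite{Vig01} in its Zelevinsky normalization.
\end{thm}

\subsection{Relation to other work and further questions}
Zelevinsky \cite{Zel} computed the highest derivatives of irreducible complex representations. His classification was extended to characteristic $\ell$ by Vign\'eras \cite{Vig98} and by M\'inguez and S\'echerre \cite{MS}. Stratifications of the category of complex representations were studied by Schneider and Zink \cite{SZ}. The closest work to ours is that of Girsch and Helm \cite{GH}. Over algebraically closed fields of characteristic zero, they show that the strata defined by degenerate Whittaker models, which are indexed by partitions of $n$, are module categories over explicit commutative rings. A single layer in Theorem~\ref{main} contains all the strata whose partition has largest part $m$, together with the extensions between them.

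Several of our tools are classical. The filtration in Section~\ref{sec:mirabolic} is an iterated form of \cite[4.13]{BZ}, and we use it as in Zelevinsky's study of homogeneous representations \cite[\S\S5--6]{Zel}. Section~\ref{sec:necessary} compares left and right derivatives, as Chan and Savin do over $\CC$ in \cite{CS}, by the root exchange method of \cite{GRS}. Lemma~\ref{limit} is modeled on the description of derivatives by asymptotics of Whittaker functions in \cite{CPS}. We rely on the Kirillov model of Matringe and Moss \cite{MM}. The word ``cyclotomic'' refers to the resemblance between the condition for $j=1$ and the defining relation of the algebras of Ariki and Koike \cite{AK}.

The main new step is the existence theorem of Section~\ref{sec:existence}. We do not lift a cyclotomic object to characteristic zero. We show instead that the obstructions to realizing it are detected one derivative at a time, and each of these can be compared with characteristic zero.

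Theorem~\ref{main} does not describe extensions between different levels, and our method is confined to $GL_n$. It would be interesting to find an analogue for classical groups, whose generic families are studied in \cite{GK}.

\section{Two examples}\label{sec:examples}

The first example shows that the scheme structure in Definition~\ref{cyc} matters.

\begin{ex}
Take $n=3$, $m=2$ and $x=\nu\oplus\nu\in\fX_2(k)$. Let $Q=k[u]/(u^d)$, with $G_1$ acting through the unramified character $y$ such that $y(\varpi)=1+u$. If $\nu y\le x$, then $T-1-u$ divides $(T-1)^2$, so $u^2=0$. Conversely, if $u^2=0$, then $y\oplus y^{-1}$ and $1\oplus1$ are unramified with the same characteristic polynomial of Frobenius, so they have the same parameter. By Theorem~\ref{main}, $(Q,x)$ is a highest derivative for $d=1,2$ and not for $d\ge3$.
\end{ex}

The second example answers the question of surjectivity left open in \cite[\S1.3]{Moss}.

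\begin{prop}
There is no collection of surjections satisfying the conditions of \cite[Thm.~1.4]{Moss}.
\end{prop}
\begin{proof}
Let $R=k[\varepsilon]/(\varepsilon^2)$. Such a collection would contain a surjection $L$ onto $\cA_R^{\gen}(2)$, defined on the deformations $\rho$ to $R$ of two-dimensional semisimple representations, and preserving the gamma factors of twists by characters. By \eqref{gammaeq} below and \cite[Thm.~7.1]{Moss}, $L(\rho)=\pi(x_\rho)$, where $x_\rho$ is the parameter of $\rho$. So every point of $\fX_2(R)$ would be of the form $x_\rho$.

Let $x$ be the parameter of the unramified representation sending a Frobenius element $\mathrm{Fr}$ to $\left(\begin{smallmatrix}1&1\\\varepsilon&1\end{smallmatrix}\right)$. The invariant function $\det(\mathrm{Fr}-1)$ has the value $-\varepsilon$ at $x$. If $x=x_\rho$, then $\rho$ is trivial modulo $\varepsilon$, and hence $\det(\rho(\mathrm{Fr})-1)=0$. This is a contradiction.
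\end{proof}

\section{Generic representations and the integral Bernstein center}\label{sec:center}

\subsection{Results from the literature}
Let $P_n\subset G_n$ be the mirabolic subgroup, consisting of the matrices with last row $(0,\dots,0,1)$. For a representation of a mirabolic subgroup $P_{b+1}$, the letter $N$ denotes the unipotent radical $F^b$ of that subgroup. We use the functors $\Phi^\pm,\Psi^\pm$ of \cite[\S3]{BZ}; see \cite[\S3.1]{EH} for integral coefficients. They are exact. Up to twists, $\Psi^-$ and $\Phi^-$ are the $N$-coinvariants and the $(N,\psi)$-coinvariants. We have $\Phi^-\Phi^+=\mathrm{id}$, $V^{(j)}=\Psi^-(\Phi^-)^{j-1}V$, and an exact sequence
\[
0\to\Phi^+\Phi^-V\to V\to\Psi^+\Psi^-V\to0.
\]
So level is defined for representations of $P_n$. The level of $V$ is at most $t\ge1$ if and only if $N$ acts trivially on $(\Phi^-)^{t-1}V$.

Put $\fW_n=\cInd_{U_n}^{G_n}\psi$. We use the following theorems.
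\begin{enumerate}
\item[(A)] Subrepresentations of finitely generated representations of $G_n$ are finitely generated. Induction from the opposite parabolic subgroup is left adjoint to $r_{a,b}$ \cite{Dat}.
\item[(B)] Each $e\cZ_n$ is reduced, flat and of finite type over $\Lambda$. After extending scalars to $\overline{\Frac\Lambda}$, the scheme $\fX_n$ becomes the classical Bernstein variety. Its $k$-points are the supercuspidal supports over $k$. Finitely generated representations are admissible over $\cZ_n$ \cite{Hel16a,DHKM24}.
\item[(C)] Each $e\fW_n$ is finitely generated and projective, with endomorphism ring $e\cZ_n$. There is a natural isomorphism $\Hom(e\fW_n,V)\cong eV^{(n)}$ \cite[\S\S3,5]{Hel16b}.
\item[(D)] There is an isomorphism $\fX_n\cong Z^1(W_F,GL_n)/\!\!/GL_n$ which interpolates the semisimple local Langlands correspondence in characteristic zero \cite{HM18,Hel20}. Here $Z^1(W_F,GL_n)$ is the moduli scheme of framed representations, which is reduced and flat \cite{DHKM25}. We normalize the isomorphism so that normalized induction corresponds to direct sum.
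\item[(E)] Let $A$ be a Noetherian $\Lambda$-algebra, and let $V$ be a finitely generated admissible $A[G_n]$-module with $V^{(n)}\cong A$. If a Whittaker function of $V$ vanishes on $P_n$, then it is zero \cite[Thm.~1.1]{MM}.
\end{enumerate}

\begin{lemma}\label{cancel}
\begin{enumerate}
\item The morphism $\fX_a\times\fX_b\to\fX_{a+b}\times\fX_b$ given by $(z,y)\mapsto(z\oplus y,y)$ is a closed immersion.
\item The action of $\cZ_{a+b}$ on $r_{a,b}V$ is induced by $\oplus:\fX_a\times\fX_b\to\fX_{a+b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may restrict to the parameters that are trivial on a fixed open subgroup of wild inertia, normal in $W_F$. These form affine schemes. By \cite[Thm.~VIII.3.6]{FS}, each function on such a scheme has the form $f(\rho(w_1),\dots,\rho(w_s))$, where $w_i\in W_F$ and $f$ is a conjugation-invariant function on $GL_n^s$. By \cite{Don}, the ring of functions is therefore generated by the coefficients of the polynomials $\det(T-\rho(w))$. The polynomial of $z$ is the quotient of that of $z\oplus y$ by the monic polynomial of $y$. So the map on rings is surjective.

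(2) This is an equality between endomorphisms of an exact functor. It holds for representations over $\overline{\Frac\Lambda}$ by \cite{BD}. Hence it holds for torsion-free representations, and so for their quotients, which are all representations.
\end{proof}

\subsection{Saturated representations}
By (C), the functor $Y\mapsto Y^{(m)}$ from $\Rep(G_m)$ to sheaves on $\fX_m$ has the fully faithful left adjoint $M\mapsto\fW_m\otimes_{\cZ_m}M$. In particular, each subsheaf $M\subset Y^{(m)}$ is the $m$-th derivative of a canonical subrepresentation of $Y$, namely the image of $\fW_m\otimes_{\cZ_m}M$. The functor preserves colimits, so it also has a right adjoint $\nabla$. This adjoint is left exact. It is fully faithful because the left adjoint is, so $(\nabla M)^{(m)}=M$.

Call $Y\in\Rep(G_m)$ \emph{saturated} if $\Hom(\sigma,Y)=\Ext^1(\sigma,Y)=0$ for every nongeneric $\sigma$.

\begin{lemma}\label{sat}
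\begin{enumerate}
\item $Y$ is saturated if and only if $Y\to\nabla(Y^{(m)})$ is an isomorphism.
\item $\nabla$ commutes with filtered colimits.
\item For $1\le j<m$, the representation $(\nabla M)^{(m-j)}$ of $G_j$ is saturated.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Adjunction gives $\Hom(\sigma,\nabla M)=0$. If $E$ is an extension of $\sigma$ by $\nabla M$, the unit $E\to\nabla(E^{(m)})=\nabla M$ splits it. Conversely, let $Y$ be saturated. The unit has nongeneric kernel and cokernel, so it is a split injection. Its cokernel then embeds in $\nabla(Y^{(m)})$, and so vanishes.

(2) Saturation can be tested on finitely generated $\sigma$, because splittings are unique and therefore glue. By (A), for such $\sigma$ both $\Hom(\sigma,-)$ and $\Ext^1(\sigma,-)$ commute with filtered colimits. So a filtered colimit of saturated representations is saturated, and (1) applies.

(3) Let $e$ be a primitive idempotent of $\cZ_{m-j}$. By (A) and (C), the exact functor $Y\mapsto eY^{(m-j)}$ has an exact left adjoint, which sends $\sigma$ to a parabolic induction of $\sigma\otimes_\Lambda e\fW_{m-j}$. This left adjoint preserves nongenericity, by the heredity of Whittaker coinvariants. An exact adjoint pair identifies $\Ext$ groups, so $e(\nabla M)^{(m-j)}$ is saturated. Now sum over $e$.
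\end{proof}

Let $Q\in\Rep(G_a;\fX_m)$. By Lemma~\ref{sat}(2), $\nabla Q$ is a smooth representation of $G_a\times G_m$. Twisted coinvariants under a unipotent subgroup of $G_a$ are a filtered colimit of direct summands, so $\nabla$ commutes with them. In particular it commutes with Jacquet functors and derivatives in the variable $G_a$.

\begin{lemma}\label{kirillov}
Every nonzero $P_m$-subrepresentation of $\nabla M$ has level $m$. More generally, for $0\le s<m$, every nonzero $P_{m-s}$-subrepresentation of $(\Phi^-)^s\nabla M$ has level $m-s$.
\end{lemma}
\begin{proof}
Suppose that $v\in\nabla M$ generates a $P_m$-representation of level less than $m$. We may assume that $v=ev$ for a primitive idempotent $e$. Let $Y=\Lambda[G_m]v$ and $M'=Y^{(m)}=\Hom(e\fW_m,Y)$. By (B) and (C), $M'$ is finite over $e\cZ_m$.

Form the Noetherian ring $A=e\cZ_m\oplus M'$, in which $M'$ has square zero. It acts on $V=e\fW_m\oplus Y$, with $\mu\in M'$ acting by $(w,y)\mapsto(0,\mu(w))$. Then $V$ is finitely generated and admissible, and $V^{(m)}\cong A$. The Whittaker function of $(0,v)$ sends $g$ to the class of $gv$ in $M'$. It vanishes on $P_m$, so it is zero by (E). Thus $Y$ is nongeneric, and $Y=0$.

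For the second assertion, apply the first to $(\Phi^+)^s\tau\subset\nabla M$, where $\tau\subset(\Phi^-)^s\nabla M$.
\end{proof}

\subsection{Gamma factors of parameters}\label{sec:gamma}
We normalize gamma factors so that they specialize to the classical ones at $X=q^{-s}$. The tensor product of the universal representations on $Z^1(W_F,GL_n)\times Z^1(W_F,GL_t)$ has a gamma factor, which interpolates the Deligne--Langlands factors and is compatible with base change \cite[Thm.~1.1]{HM15}. Since the base is reduced and flat, its coefficients are invariant functions. This defines $\gamma(x\otimes y,X,\psi)$ for parameters $x,y$. For $t<n$ we have
\begin{equation}\label{gammaeq}
\gamma(\pi(x)\times\pi(y),X,\psi)=\gamma(x\otimes y,X,\psi).
\end{equation}
Indeed, as in \cite{HM18}, both sides are pulled back from the reduced flat scheme $\fX_n\times\fX_t$, and they agree at its points of characteristic zero.

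\section{Induced representations and the mirabolic subgroup}\label{sec:mirabolic}

Let $n=a+m$ with $m\ge1$. For $Q\in\Rep(G_a;\fX_m)$ put
\[
I(Q)=i_{a,m}(\nabla Q).
\]
The functor $I$ is right adjoint to $V\mapsto V^{(m)}$. We write $\approx$ for an isomorphism up to twisting each factor of the group by a power of $\nu^{1/2}$. Such twists affect neither level nor saturation.

Let $e_1,\dots,e_n$ be the standard basis of the row space $F^n$, and let $E_s$ be the span of the last $s$ basis vectors. Sending a matrix to the span of its last $m$ rows, we regard elements of $I(Q)$ as sections over the Grassmannian of $m$-planes $L\subset F^n$.

Fix $1\le t\le m$ and put $b=n-t$. Let $H_t\subset U_n$ consist of the matrices whose nonzero off-diagonal entries lie in the last $t-1$ columns. Then
\[
\Omega_t(Q)=I(Q)_{H_t,\psi}\approx(\Phi^-)^{t-1}I(Q)
\]
is a representation of $P_{b+1}$. For $0\le j\le t$, the open set $\{L:L\cap E_j=0\}$ is stable under $P_{b+1}H_t$. The sections supported on it define a subrepresentation $\Fil^j\Omega_t(Q)$. We put $\Fil^{t+1}=0$ and $\gr^j=\Fil^j/\Fil^{j+1}$. Note that $\Fil^j=0$ for $j>a$.

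For $0\le j\le\min(a,t)$ put
\[
w_j=\begin{pmatrix}1_{a-j}&0&0\\0&0&1_j\\0&1_m&0\end{pmatrix},\qquad
L_j=\langle e_{a-j+1},\dots,e_{n-j}\rangle .
\]
The last $m$ rows of $w_j$ span $L_j$. Let $S_j$ be the stabilizer of $L_j$ in $P_{b+1}$. Let $B_j\subset H_t$ be the subgroup whose nonzero off-diagonal entries lie in rows $a-j+1,\dots,n-j$ and in the last $j$ columns.

\begin{prop}\label{filtration}
For $0\le j\le\min(a,t)$ there is an isomorphism, natural in $Q$,
\begin{equation}\label{integral}
\gr^j\Omega_t(Q)\overset{\sim}{\longrightarrow}\cInd_{S_j}^{P_{b+1}}A_j,\qquad
f\longmapsto\Big(g\mapsto\int_{B_j}\psi(h)^{-1}[f(w_jhg)]\,dh\Big).
\end{equation}
Here $A_j$ is the following quotient of $\nabla Q$, and $[\,\cdot\,]$ is the quotient map.
\begin{enumerate}
\item If $j<t$, then $S_j$ is block upper triangular with diagonal blocks $G_{a-j}\times P_{m-t+j+1}$. It acts through these blocks on
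\[
A_j\approx(\Phi^-)^{t-1-j}\nabla(Q^{(j)}).
\]
\item If $j=t$, then $S_t$ consists of the matrices $\left(\begin{smallmatrix}g&*&u\\0&h&0\\0&0&1\end{smallmatrix}\right)$ with $h\in G_m$. It acts through $\left(\left(\begin{smallmatrix}g&u\\0&1\end{smallmatrix}\right),h\right)\in P_{a-t+1}\times G_m$ on
\[
A_t\approx\nabla\big((\Phi^-)^{t-1}Q\big).
\]
\end{enumerate}
\end{prop}
\begin{proof}
The group $P_{b+1}H_t$ is generated by $G_b$ and $U_n$. By the Bruhat decomposition, its orbits on the Grassmannian are represented by coordinate subspaces, and are classified by the sets
\[
\Sigma(L)=\{1\le s\le t:L\cap E_s\neq L\cap E_{s-1}\}.
\]
Let $L$ be a coordinate subspace. Its stabilizer is the semidirect product of its stabilizers $S$ in $P_{b+1}$ and $H_L$ in $H_t$. Integration over $H_L\backslash H_t$ identifies the $(H_t,\psi)$-coinvariants of the compactly supported sections on the orbit of $L$ with $\cInd_S^{P_{b+1}}$ of a twist of $(\nabla Q)_{H_L,\psi}$. Here $H_L$ acts on $\nabla Q$ through $GL(F^n/L)\times GL(L)$.

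Suppose that $s\in\Sigma(L)$ and $s+1\notin\Sigma(L)$ for some $s<t$. The root subgroup in position $(n-s,n-s+1)$ lies in $H_t$, and acts trivially on $L$ and on $F^n/L$. Since $\psi$ is nontrivial on it, the orbit contributes nothing. The remaining orbits have $\Sigma=\{j+1,\dots,t\}$ for some $j$, and are the orbits of the $L_j$. The orbit of $L_j$ is closed in $\{L\cap E_j=0\}$, and it is the only orbit that contributes to $\gr^j$.

For $L=L_j$, the group $B_j$ is a set of representatives for $H_L\backslash H_t$. If $j<t$, then $H_L$ acts on $F^n/L$ through the last $j$ columns of $U_a$, and on $L$ through the last $t-1-j$ columns of $U_m$. The character $\psi$ factors through this action. It gives the characters defining the $j$-th derivative for $G_a$ and the functor $(\Phi^-)^{t-1-j}$ for $G_m$. If $j=t$, then $H_L$ acts trivially on $L$, and on $F^n/L$ through the last $t-1$ columns of $U_a$, with the character defining $(\Phi^-)^{t-1}$. This gives the stated $A_j$.
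\end{proof}

For $1\le t\le m$, restriction of functions to $G_{n-t}\times G_t$ gives the closed-cell quotient $r_{n-t,t}I(Q)\to i_{a,m-t}(r_{m-t,t}\nabla Q)$. Taking $(U_t,\psi)$-coinvariants, we obtain a $\cZ_t$-linear map
\[
c_t:I(Q)^{(t)}\longrightarrow i_{a,m-t}\big((\nabla Q)^{(t)}\big),
\]
natural in $Q$. The derivative on the right is taken in the variable $G_m$. The map $c_m:I(Q)^{(m)}\to Q$ is the counit of the adjunction.

\begin{cor}\label{key}
\begin{enumerate}
\item If $(t,j)\neq(m,0)$, then $\gr^j\Omega_t(Q)$ has no nonzero $N$-fixed vector.
\item $I(Q)$ has no nonzero $P_n$-subrepresentation of level less than $m$.
\item If $V\subset I(Q)$ is a subrepresentation of level at most $m$, then $c_t$ is injective on $V^{(t)}$ for $1\le t\le m$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Since $N$ is normal in $P_{b+1}$, an $N$-fixed vector in $\cInd A_j$ is a left $N$-invariant function. If $j=t$, then $S_t\backslash S_tN\cong F^m$ is closed and noncompact, so the function is zero. If $j<t$, then $N\subset S_j$, and the function takes values in $A_j^N$. This is a representation of $P_{m-t+j+1}$ of level at most $1$. Since $m-t+j+1\ge2$, it vanishes by Lemma~\ref{kirillov}.

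(2) A nonzero $P_n$-subrepresentation of level $t$ gives a nonzero $N$-fixed vector in $\Omega_t(Q)$. For $t<m$ this contradicts (1).

(3) Let $O\subset I(Q)$ consist of the sections supported on $\{e_n\notin L\}$. It is $P_n$-stable, and $O_{H_t,\psi}=\Fil^1\Omega_t(Q)$. By (1), $O$ has no nonzero subrepresentation of level at most $m$. Hence $V\cap O=0$, and $V_{H_t,\psi}$ embeds in $\gr^0\Omega_t(Q)$. Now take $N$-coinvariants. By \eqref{integral} with $j=0$, the resulting injection is $c_t$.
\end{proof}

\begin{cor}\label{span}
If $V\in\Rep(G_n)$ is generated by a $P_n$-subrepresentation of level at most $m$, then $V$ has level at most $m$.
\end{cor}
\begin{proof}
Suppose that $V$ has level $d>m$. The unit $V\to I(V^{(d)})$ is nonzero. By Corollary~\ref{key}(2), applied with $d$ in place of $m$, it kills the generating subrepresentation. This is a contradiction.
\end{proof}

\section{Full faithfulness of the highest derivative}

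\begin{prop}\label{subobjects}
Let $V\in\Rep(G_{a+m})$ have level at most $m$. Every subobject of $V^{(m)}$ in $\Rep(G_a;\fX_m)$ is the $m$-th derivative of a subrepresentation of $V$.
\end{prop}
\begin{proof}
Let $Q'$ be a subobject and put $Q=V^{(m)}/Q'$. Let $V'$ and $V''$ be the kernel and image of the adjoint map $V\to I(Q)$. The projection $V^{(m)}\to Q$ factors as $V^{(m)}\to V''^{(m)}\to Q$. The second map is injective by Corollary~\ref{key}(3). So $V'^{(m)}=Q'$.
\end{proof}

\begin{lemma}\label{pure}
A representation $V$ of level at most $m$ has subrepresentations $V_2\subset V_1$ such that $V_2$ and $V/V_1$ have level less than $m$, and $V_1/V_2$ is pure of level $m$.
\end{lemma}
\begin{proof}
Let $V_1$ be generated by $(\Phi^+)^{m-1}(\Phi^-)^{m-1}V\subset V$. Then $V_1^{(m)}=V^{(m)}$. Any subrepresentation $V'$ with $V'^{(m)}=V^{(m)}$ satisfies $(\Phi^-)^{m-1}V'=(\Phi^-)^{m-1}V$, and so contains $V_1$. Hence $V_1$ has no nonzero quotient of level less than $m$. Take for $V_2$ the sum of the subrepresentations of $V_1$ of level less than $m$.
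\end{proof}

\begin{prop}\label{ff}
On representations that are pure of level $m$, the functor $V\mapsto V^{(m)}\in\Rep(G_a;\fX_m)$ is fully faithful.
\end{prop}
\begin{proof}
A map $V_1\to V_2$ with zero $m$-th derivative has image of level less than $m$, so it is zero. Given a morphism $V_1^{(m)}\to V_2^{(m)}$, choose $\Gamma\subset V_1\oplus V_2$ such that $\Gamma^{(m)}$ is its graph, by Proposition~\ref{subobjects}. The kernel of $\Gamma\to V_1$ is a subrepresentation of $V_2$, its cokernel is a quotient of $V_1$, and both have level less than $m$. So both vanish, and $\Gamma$ is the graph of the required map.
\end{proof}

\section{Highest derivatives are cyclotomic}\label{sec:necessary}

For $V\in\Rep(G_{a+m})$, the \emph{left derivative} is the representation ${}^{(m)}V=(r_{m,a}V)_{U_m,\psi}$ of $G_a$.

\begin{lemma}\label{exchange}
For $V$ pure of level $m$, there is a natural isomorphism ${}^{(m)}V\cong\nu V^{(m)}$ of representations of $G_a$.
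\end{lemma}
\begin{proof}
We may assume $a\ge1$. For $1\le i\le m$, let $X_i\cong F^a$ be the unipotent group with entries in row $a+i$ and the first $a$ columns, and let $Y_i$ be its transpose. Place $U_m$ in the lower right corner, and put
\[
J_i=U_m\cdot X_1\cdots X_{i-1}\cdot Y_{i+1}\cdots Y_m .
\]
This is the unipotent radical of a parabolic subgroup, and it is normalized by $G_a$. It has a character $\psi$ which extends the one on $U_m$ and is trivial on the other factors.

For $i<m$, let $C=J_i\cap J_{i+1}$, so that $J_i=CY_{i+1}$ and $J_{i+1}=CX_i$. Both $X_i$ and $Y_{i+1}$ normalize $(C,\psi)$. They act on $V_{C,\psi}$ with commutator $\psi(xy)$, where $x$ is a row vector and $y$ is a column vector. By Fourier transform along $Y_{i+1}$, which is available because $\Lambda$ contains $1/p$ and the $p$-power roots of unity, $V_{C,\psi}$ is the module of compactly supported sections of a sheaf on the dual group of $Y_{i+1}$. The group $X_i$ permutes the stalks simply transitively. Therefore $v\mapsto(x\mapsto[xv])$ is an isomorphism $V_{C,\psi}\to C_c^\infty(X_i,V_{J_i,\psi})$, and
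\[
\theta(v)=\int_{X_i}[xv]\,dx
\]
induces a bijection $V_{J_{i+1},\psi}\to V_{J_i,\psi}$. For $g\in G_a$, the substitution $x\mapsto xg$ gives $\theta(gv)=\nu(g)^{-1}g\theta(v)$. Since $V$ has level at most $m$, the group $Y_1$ acts trivially on $V_{J_1,\psi}$. Hence, naturally in $V$,
\begin{equation}\label{chain}
V_{J_m,\psi}\cong\nu^{1-m}V_{J_1,\psi}=\nu^{1-m/2}V^{(m)}.
\end{equation}

The scalar $\varpi\in G_a$ is an automorphism of the object $V^{(m)}$. By Proposition~\ref{ff} it is induced by an automorphism of $V$. By \eqref{chain}, $\varpi$ therefore acts on $V_{J_m,\psi}$ as an automorphism of $V$ does, and so its action commutes with that of $X_m$. Thus $x$ and $\varpi^rx$ act in the same way for all $x\in X_m$ and all $r$. By smoothness, $X_m$ acts trivially. Conjugating $J_mX_m$ by a permutation matrix, we get $V_{J_m,\psi}=V_{J_mX_m,\psi}\cong\nu^{-m/2}\,{}^{(m)}V$. Comparison with \eqref{chain} proves the lemma.
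\end{proof}

\begin{prop}\label{necessary}
If $V\in\Rep(G_{a+m})$ has level at most $m$, then $V^{(m)}$ is cyclotomic.
\end{prop}
\begin{proof}
By Lemma~\ref{pure} we may assume that $V$ is pure. Put $Q=V^{(m)}$. The unit $V\to I(Q)$ is injective, because its kernel has level less than $m$. By Proposition~\ref{ff}, the action of $\cZ_m$ on $Q$ lifts to an action on $V$ by $G_{a+m}$-endomorphisms, and the unit is $\cZ_m$-linear. So $V$ is a sheaf on $\fX_m$, and $V^{(j)}$ is a sheaf on $\fX_m\times\fX_j$.

Let $1\le j\le a$. We claim that $V^{(j)}$ is supported on $\{y\le x\}$. For $j>m$ it is zero. Let $j\le m$. The action of $\cZ_m$ on $\nabla Q$ by functoriality equals its action as the center, because the two agree on $(\nabla Q)^{(m)}$. By Lemma~\ref{cancel}(2), $(\nabla Q)^{(j)}$ is supported on $\{y\le x\}$. The map $c_j$ is linear over $\cZ_m$ and $\cZ_j$, and is injective on $V^{(j)}$ by Corollary~\ref{key}(3). This proves the claim.

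Transitivity of Jacquet functors and Lemma~\ref{exchange} give
\[
{}^{(m)}(V^{(j)})=({}^{(m)}V)^{(j)}\cong(\nu Q)^{(j)}.
\]
These identifications are $\cZ_j$-linear. They are natural in $V$, so they are also linear for the action of $\cZ_m$ just defined. Hence $(\nu Q)^{(j)}$ is supported on $\{y\le x\}$. This means that $Q^{(j)}$ is supported on $\{\nu y\le x\}$.
\end{proof}

\section{Cyclotomic objects are highest derivatives}\label{sec:existence}

\subsection{Two lemmas}
The first lemma realizes the conditions of Definition~\ref{cyc} one at a time.

\begin{lemma}\label{tworow}
Let $1\le j\le m$, and let $M$ be a sheaf on $\fX_m\times\fX_j$ supported on $\{\nu y\le x\}$. There is a representation $V$ of $G_{j+m}$, of level at most $m$, with $(V^{(m)})^{(j)}\cong M$.
\end{lemma}
\begin{proof}
The class of sheaves of the form $(V^{(m)})^{(j)}$ is closed under direct sums. A subsheaf $M'$ of such a sheaf is the $j$-th derivative of the image of $\fW_j\otimes_{\cZ_j}M'\to V^{(m)}$, and this image is $\cZ_m$-stable. By Proposition~\ref{subobjects}, the class is therefore closed under subobjects and quotients.

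The scheme $\{\nu y\le x\}\cong\fX_{m-j}\times\fX_j$ is a disjoint union of affine schemes that are flat and of finite type over $\Lambda$, with reduced generic fibers. Each coordinate ring embeds in a finite product of algebraically closed fields $\kappa$ of characteristic zero, which are abstractly isomorphic to $\CC$. So it is enough to realize the module $\kappa$ attached to a point $(z,y)\in(\fX_{m-j}\times\fX_j)(\kappa)$.

Let $\{\tau_1,\dots,\tau_r\}$ and $\{\rho_1,\dots,\rho_s\}$ be the cuspidal supports over $\kappa$ given by $z$ and $y$. Let $Z_i$ be the nongeneric irreducible subrepresentation of $\rho_i\times\nu\rho_i$. Its only nonzero derivative of positive order is $\rho_i$ \cite[\S3]{Zel}. Put
\[
V=\tau_1\times\dots\times\tau_r\times Z_1\times\dots\times Z_s .
\]
By the Leibniz rule, $V$ has level $m$ and $V^{(m)}=\rho_1\times\dots\times\rho_s$. So $(V^{(m)})^{(j)}$ is a line over $\kappa$, on which $\cZ_j$ acts through $y$ and $\cZ_m$ acts through some point $x$. By Lemma~\ref{cancel}, $x\oplus y=z\oplus y\oplus\nu y$, and hence $x=z\oplus\nu y$.
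\end{proof}

The second lemma produces $N$-fixed vectors.

\begin{lemma}\label{limit}
Let $\cE$ be a representation of $P_{j+1}$, with $j\ge1$. Suppose that the scalar $\varpi\in G_j$ acts on $\cE_N$ as some automorphism $T$ of the representation $\cE$ does. If $\Hom_{P_j}(\cE_N,\cE_{N,\psi})=0$, then $\cE^N\to\cE_N$ is surjective.
\end{lemma}
\begin{proof}
Regard $\cE$ as the compactly supported sections of a sheaf on the dual group $F^j$ of $N$. The stalk at $0$ is $\cE_N$, and the stalk at $e_j$ is $\cE_{N,\psi}$. For $v\in\cE$ and $g\in G_j$, the class $[gv]\in\cE_{N,\psi}$ is zero if and only if $v$ vanishes at $e_jg$. In particular, if $v$ maps to zero in $\cE_N$, then $[\varpi^rv]=0$ for large $r$.

Apply this to $\varpi v-Tv$, for any $v$. It shows that the sequence $T^{-r}[\varpi^rv]$ is eventually constant. Its limit depends only on the image of $v$ in $\cE_N$, and is $P_j$-equivariant in $v$. By hypothesis the limit is zero.

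Since $v$ has finitely many translates under $GL_j(\mathcal O_F)$, it follows that $v$ vanishes on a punctured neighborhood of $0$. Multiply $v$ by the characteristic function of a small neighborhood of $0$. The result is supported at $0$, so it is fixed by $N$, and it has the same image in $\cE_N$ as $v$.
\end{proof}

\subsection{The obstructions}
For $Q\in\Rep(G_a;\fX_m)$ write $\Omega(Q)=\Omega_m(Q)$. This is a representation of $P_{a+1}$, and $\gr^0\Omega(Q)\approx Q$ with $N$ acting trivially. By Corollary~\ref{key}(1), the map
\begin{equation}\label{good}
\big(\Omega(Q)/\Fil^{j+1}\big)^N\longrightarrow Q
\end{equation}
is injective for $0\le j\le\min(a,m)$. We say that $Q$ is \emph{$j$-split} if this map is bijective. Every $Q$ is $0$-split. If $V$ has level at most $m$, then $V^{(m)}$ is $j$-split for all $j$, because the unit sends $V_{H_m,\psi}$ into $\Omega(V^{(m)})^N$.

Suppose that $Q$ is $(j-1)$-split. Let $\cE_j(Q)\subset\Omega(Q)/\Fil^{j+1}$ be the inverse image of $(\Omega(Q)/\Fil^j)^N$. We obtain an extension of representations of $P_{a+1}$, natural in $Q$,
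\begin{equation}\label{ext}
0\to\gr^j\Omega(Q)\to\cE_j(Q)\to\gr^0\Omega(Q)\to0 .
\end{equation}
It splits if and only if $Q$ is $j$-split. In that case $\cE_j(Q)^N$ is the unique complement to $\gr^j\Omega(Q)$.

\begin{lemma}\label{subsplit}
A subobject of a $j$-split object is $j$-split.
\end{lemma}
\begin{proof}
The functor $Q\mapsto\Omega(Q)/\Fil^{j+1}$ is left exact, since it is the composite of $\nabla$ with an exact functor. Let $Q'\subset Q$ and $v\in Q'$, and let $\tilde v\in\Omega(Q)/\Fil^{j+1}$ be the $N$-fixed lift of $v$. By the injectivity of \eqref{good} for $Q/Q'$, the image of $\tilde v$ in $\Omega(Q/Q')/\Fil^{j+1}$ is zero. So $\tilde v$ lies in $\Omega(Q')/\Fil^{j+1}$.
\end{proof}

We first treat the extension \eqref{ext} when $a=j$.

\begin{prop}\label{top}
Let $1\le j\le m$, and let $Q\in\Rep(G_j;\fX_m)$ be $(j-1)$-split. If $M=Q^{(j)}$ is supported on $\{\nu y\le x\}$, then $Q$ is $j$-split.
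\end{prop}
\begin{proof}
Put $A=\gr^j\Omega(Q)$. By Proposition~\ref{filtration},
\[
A\approx(\Phi^-)^{m-1-j}\nabla M\quad(j<m),\qquad
A\approx\cInd_{G_m}^{P_{m+1}}\nabla M\quad(j=m).
\]
In both cases $A$ depends functorially on $M$ alone, and
\begin{equation}\label{stalks}
A_N\approx(\nabla M)^{(m-j)},\qquad A_{N,\psi}\approx(\Phi^-)^{m-j}\nabla M .
\end{equation}
For $j=m$ the right sides mean $\nabla M$ and its restriction to $P_m$. Let $\sigma$ be the cokernel of $\cE_j(Q)^N\to\gr^0\Omega(Q)$. We must show that $\sigma=0$.

\emph{Step 1: $\sigma$ is nongeneric.} Choose $V$ as in Lemma~\ref{tworow} and put $Q'=V^{(m)}$. Then $Q'$ is $j$-split and $Q'^{(j)}\cong M$. Let $Q''\subset Q\oplus Q'$ be the image of $\fW_j\otimes_{\cZ_j}M$ under the map given by the diagonal embedding of $M$. It is $(j-1)$-split by Lemma~\ref{subsplit}.

Both projections $Q\leftarrow Q''\to Q'$ are isomorphisms on $j$-th derivatives, and hence on $\gr^j\Omega$. The extension \eqref{ext} for $Q''$ is therefore the pullback of the one for $Q'$, and it splits. Thus every vector in the image of $Q''\to Q$ has an $N$-fixed lift to $\cE_j(Q)$. So $\sigma$ is a quotient of a twist of the cokernel of $Q''\to Q$, which is nongeneric.

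\emph{Step 2: $\sigma$ is zero.} Put $\cE'=\cE_j(Q)/\cE_j(Q)^N$. This is an extension of $\sigma$ by $A$. Since $N$ is a union of pro-$p$ groups, an extension of trivial representations of $N$ is trivial. So $\cE'^N=0$.

By \eqref{stalks} and Lemma~\ref{sat}, $A_N$ is saturated. Hence the sequence
\[
0\to A_N\to\cE'_N\to\sigma\to0
\]
has a unique $G_j$-equivariant splitting. Let $\cE\subset\cE'$ be the inverse image of the resulting copy of $\sigma$. Then $\cE_N=\sigma$ and $\cE_{N,\psi}=A_{N,\psi}$. By \eqref{stalks} and Lemma~\ref{kirillov}, every nonzero $P_j$-subrepresentation of $A_{N,\psi}$ has level $j$, whereas $\sigma$ has level less than $j$. So $\Hom_{P_j}(\cE_N,\cE_{N,\psi})=0$.

The scalar $\varpi\in G_j$ is an automorphism of the object $Q$. By functoriality it induces an automorphism of the $P_{j+1}$-representation $\cE'$. This automorphism preserves $\cE$, by uniqueness of the splitting. After multiplication by a power of $\sqrt q$, it acts on $\cE_N$ as $\varpi\in G_j\subset P_{j+1}$ does. Lemma~\ref{limit} now shows that $\cE^N$ surjects onto $\sigma$. Since $\cE^N=0$, we get $\sigma=0$.
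\end{proof}

The case of general $a$ reduces to this one by Frobenius reciprocity.

\begin{prop}\label{allsplit}
A cyclotomic object $Q\in\Rep(G_a;\fX_m)$ is $j$-split for $0\le j\le\min(a,m)$.
\end{prop}
\begin{proof}
We use induction on $j$. Suppose that $j\ge1$ and that $Q$ is $(j-1)$-split. Regard $Q_j=r_{a-j,j}Q$ as an object of $\Rep(G_j;\fX_m)$ on which $G_{a-j}$ acts by automorphisms. Then $Q_j^{(j)}=Q^{(j)}$.

Restrict functions to the lower right copy of $G_{j+m}$, and compose them with $\nabla Q\to\nabla Q_j$. After inserting the modulus character, this gives the closed-cell quotient $r_{a-j,j+m}I(Q)\to I(Q_j)$. It restricts sections to the planes $L\subset E_{j+m}$, so it induces a map
\[
\beta:\Omega(Q)\longrightarrow\Omega(Q_j)
\]
that respects the filtrations. Let $S\subset P_{a+1}$ be the block upper triangular subgroup with diagonal blocks $G_{a-j}\times P_{j+1}$. We let it act on the target through these blocks, twisted so that $\beta$ is $S$-equivariant. On $\gr^0$, the map $\beta$ is the surjection $Q\to Q_j$. It sends $N$-fixed vectors to $N$-fixed vectors, so $Q_j$ is $(j-1)$-split. By Proposition~\ref{top}, $Q_j$ is $j$-split.

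We claim that the map
\begin{equation}\label{frob}
\gr^j\Omega(Q)\longrightarrow\Ind_S^{P_{a+1}}\gr^j\Omega(Q_j)
\end{equation}
adjoint to $\beta$ is an isomorphism. Both $w_j$ and $B_j$ lie in $G_{j+m}$, so \eqref{integral} is the same integral for $Q$ and for $Q_j$. If $j<m$, then $S=S_j$, and $\beta$ becomes evaluation at $1$ on $\Ind_S^{P_{a+1}}A_j$. This proves the claim in that case. If $j=m$, then $\beta$ becomes restriction of functions from $P_{a+1}$ to $P_{m+1}$, followed by the map on values induced by $(\Phi^-)^{m-1}Q\to Q^{(m)}$. The latter map is bijective, because a cyclotomic object has level at most $m$. Since $S_m\backslash S=G_m\backslash P_{m+1}$, the claim follows from induction in stages.

The projection $\cE_j(Q_j)\to\gr^j\Omega(Q_j)$ along the $N$-fixed vectors is $S$-equivariant. Compose it with $\beta:\cE_j(Q)\to\cE_j(Q_j)$, apply Frobenius reciprocity, and invert \eqref{frob}. We obtain a $P_{a+1}$-equivariant retraction $\cE_j(Q)\to\gr^j\Omega(Q)$. So \eqref{ext} splits, and $Q$ is $j$-split.
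\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
On pure representations, the functor takes cyclotomic values by Proposition~\ref{necessary}, and it is fully faithful by Proposition~\ref{ff}.

Let $Q$ be cyclotomic. By Proposition~\ref{allsplit}, $\Omega(Q)^N$ surjects onto $Q$. Put
\[
\omega=(\Phi^+)^{m-1}\Big(\big((\Phi^-)^{m-1}I(Q)\big)^N\Big)\subset I(Q).
\]
This is a $P_n$-subrepresentation of level at most $m$, and $c_m$ maps $\omega^{(m)}$ onto $Q$. Let $V$ be the $G_n$-subrepresentation generated by $\omega$. It has level at most $m$ by Corollary~\ref{span}. The map $c_m:V^{(m)}\to Q$ is surjective, and it is injective by Corollary~\ref{key}(3). By Lemma~\ref{pure} we may replace $V$ by a pure representation. This proves the first assertion.

By Lemma~\ref{pure}, every object of the quotient category is isomorphic to a pure one. Pure representations have no nonzero subobject or quotient in the Serre subcategory, so morphisms between them are unchanged in the quotient category. This proves the second assertion.
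\end{proof}

\section{The converse theorem}

\begin{prop}\label{infchar}
Let $R$ be a $\Lambda$-algebra. Let $V_1,V_2$ be $R[G_n]$-modules that are pure of level $m$, and on which $\cZ_n$ acts through the same point of $\fX_n(R)$. Then
\[
\Hom_{R[G_n]}(V_1,V_2)=\Hom_{R[G_{n-m}]}(V_1^{(m)},V_2^{(m)}).
\]
Moreover, every $R[G_{n-m}]$-submodule of $V_1^{(m)}$ is the $m$-th derivative of a subrepresentation of $V_1$.
\end{prop}
\begin{proof}
An $R[G_{n-m}]$-linear map between the derivatives commutes with $\cZ_n$ and with $\cZ_{n-m}$. By Lemma~\ref{cancel} it commutes with $\cZ_m$. By Proposition~\ref{ff} it lifts uniquely, and the lift is $R$-linear by uniqueness. For the same reason, an $R[G_{n-m}]$-submodule is $\cZ_m$-stable, so Proposition~\ref{subobjects} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Let $x_1,x_2$ be the infinitesimal characters. By \cite[Thm.~7.1]{Moss}, a nilpotent lift on $G_n$ is determined by its gamma factors against the nilpotent lifts on $G_t$ with $t\le\lfloor n/2\rfloor$. So $\pi(x_1)=\pi(x_2)$, and $x_1=x_2$. Now apply Proposition~\ref{infchar}.
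\end{proof}

Proposition~\ref{infchar} also recovers the irreducibility of the highest derivative of an irreducible $k$-representation. It has the following consequence for deformations.

\begin{cor}
Let $\pi\in\operatorname{Irr}_k(G_n)$, and let $R$ be an Artin local $k$-algebra with residue field $k$. Let $V$ be a smooth $R$-flat $R[G_n]$-module with $V\otimes_Rk\cong\pi$. Then $V$ and its iterated highest derivatives have infinitesimal characters, and these determine $V$ up to isomorphism.
\end{cor}
\begin{proof}
The module $V$ has a filtration of length $\dim_kR$ whose graded pieces are isomorphic to $\pi$. So $V$ is pure, of the same level $m$ as $\pi$. Since $\Hom_{R[G_n]}(V,\pi)=k$, we have $\dim_k\End_{R[G_n]}(V)\le\dim_kR$. Hence $\End_{R[G_n]}(V)=R$, and $V$ has an infinitesimal character. The derivative is exact and commutes with tensor products, so $V^{(m)}$ is an $R$-flat deformation of the irreducible representation $\pi^{(m)}$. The result follows from Proposition~\ref{infchar} by induction on $n$.
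\end{proof}

\section{Characterizing the mod-$\ell$ correspondence with its monodromy}

\begin{proof}[Proof of Theorem~\ref{char}]
For existence, put $L_{R,n}(x)=\pi(x)$. These maps are bijective, and they satisfy (1) and (2) by (D) and \eqref{gammaeq}. For $R=k$ they give the semisimple correspondence of \cite{Vig01}. Indeed, every $k$-point of the flat scheme $\fX_n$ lifts to characteristic zero, and both correspondences are compatible with reduction.

To $\phi\in\cD(n)$, Vign\'eras attaches a multiset of supercuspidal segments $\Delta_i$, one for each chain. Let $I_\phi$ be the product of the representations $Z(\Delta_i)$. Its highest derivative is $I_{\phi^-}$. Iterating down to $G_0$ gives a sequence of derivative functors whose composite sends $I_\phi$ to a line. The representation $Z(\phi)$ is the unique irreducible subquotient of $I_\phi$ that this composite does not kill, and $\phi\mapsto Z(\phi)$ is a bijection onto $\operatorname{Irr}_k(G_n)$ (see \cite[V.9]{Vig98} and \cite[\S9]{MS}).

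Put $L_n(\phi)=Z(\phi)$. It has the required supercuspidal support. Its highest derivative is an irreducible subquotient of $I_{\phi^-}$ that is not killed by the remaining functors in the sequence. So it is $Z(\phi^-)$, and (3) holds.

For uniqueness, let $(L'_n,L'_{R,n})$ be another such collection, and use induction on $n$. By (1), $L'_{R,1}=L_{R,1}$. Let $n\ge2$. For $t<n$, the maps $L'_{R',t}=L_{R',t}$ are surjective. So (2) says that $L'_{R,n}(x)$ and $L_{R,n}(x)$ have the same gamma factors against all nilpotent lifts of smaller rank. They are equal by \cite[Thm.~7.1]{Moss}.

Now (3) shows, for any $n\ge1$, that $L'_n(\phi)$ and $L_n(\phi)$ have the same supercuspidal support, and hence the same infinitesimal character. By induction they have the same highest derivative. They are isomorphic by Proposition~\ref{infchar}.
\end{proof}

\begin{thebibliography}{DHKM25}

\bibitem[AK94]{AK} S.~Ariki and K.~Koike, \emph{A Hecke algebra of $(\mathbb Z/r\mathbb Z)\wr\mathfrak S_n$ and construction of its irreducible representations}, Adv. Math. 106 (1994).

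\bibitem[BD84]{BD} J.~Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P.~Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[BZ77]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).

\bibitem[CS21]{CS} K.~Y. Chan and G.~Savin, \emph{A vanishing Ext-branching theorem for $(\mathrm{GL}_{n+1}(F),\mathrm{GL}_n(F))$}, Duke Math. J. 170 (2021).

\bibitem[CPS17]{CPS} J.~Cogdell and I.~Piatetski-Shapiro, \emph{Derivatives and $L$-functions for $GL_n$}, in Representation theory, number theory, and invariant theory, Progr. Math. 323, 2017.

\bibitem[Dat09]{Dat} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[DHKM24]{DHKM24} J.-F. Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

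\bibitem[DHKM25]{DHKM25} J.-F. Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. 27 (2025).

\bibitem[Don92]{Don} S.~Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992).

\bibitem[EH14]{EH} M.~Emerton and D.~Helm, \emph{The local Langlands correspondence for $\mathrm{GL}_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GRS11]{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{The descent map from automorphic representations of $\mathrm{GL}(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GH25]{GH} J.~Girsch and D.~Helm, \emph{On families of degenerate representations of $\mathrm{GL}_n(F)$}, arXiv:2504.02098.

\bibitem[GK26]{GK} J.~Girsch and R.~Kurinczuk, \emph{Langlands--Shahidi gamma factors and local transfer in families}, arXiv:2610.31615.

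\bibitem[Hel16a]{Hel16a} D.~Helm, \emph{The Bernstein center of the category of smooth $W(k)[\mathrm{GL}_n(F)]$-modules}, Forum Math. Sigma 4 (2016).

\bibitem[Hel16b]{Hel16b} D.~Helm, \emph{Whittaker models and the integral Bernstein center for $\mathrm{GL}_n$}, Duke Math. J. 165 (2016).

\bibitem[Hel20]{Hel20} D.~Helm, \emph{Curtis homomorphisms and the integral Bernstein center for $\mathrm{GL}_n$}, Algebra Number Theory 14 (2020).

\bibitem[HM15]{HM15} D.~Helm and G.~Moss, \emph{Deligne--Langlands gamma factors in families}, preprint, 2015.

\bibitem[HM18]{HM18} D.~Helm and G.~Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).

\bibitem[MM22]{MM} N.~Matringe and G.~Moss, \emph{The Kirillov model in families}, Monatsh. Math. 198 (2022).

\bibitem[MS14]{MS} A.~M\'inguez and V.~S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $\mathrm{GL}_m(D)$}, Duke Math. J. 163 (2014).

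\bibitem[Mos19]{Moss} G.~Moss, \emph{Characterizing the mod-$\ell$ local Langlands correspondence by nilpotent gamma factors}, arXiv:1905.13487.

\bibitem[SZ99]{SZ} P.~Schneider and E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. 517 (1999).

\bibitem[Vig98]{Vig98} M.-F. Vign\'eras, \emph{Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. 4 (1998).

\bibitem[Vig01]{Vig01} M.-F. Vign\'eras, \emph{Correspondance de Langlands semi-simple pour $GL(n,F)$ modulo $\ell\neq p$}, Invent. Math. 144 (2001).

\bibitem[Zel80]{Zel} A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).

\end{thebibliography}
\end{document}
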